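\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Time-Periodic Smooth Solutions of the One-Dimensional Compressible Euler Equation with Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polytropic gas lying on a flat ground under constant gravity has equilibria bounded above by a physical vacuum. Hsu, Lin, Makino and Yang showed that the linear oscillations about an equilibrium approximate true solutions on a bounded time interval, and left the existence of time-periodic solutions open. We prove that small non-trivial smooth periodic solutions exist for every adiabatic exponent $\gamma>1$ except $\gamma=3$, for which there are none. They have expansions in the amplitude, to any prescribed order, which are valid for all time. For $\gamma\ne3$ all but finitely many linear modes are continued in this way. For $\gamma=5/3,7/5,\dots$, and for all $\gamma$ outside a countable set, every mode is continued, while for certain $\gamma$ some mode cannot be. The proof reduces the free boundary problem to an integral equation for the sound speed at the ground, which is solved by a Newton iteration with small divisors.
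\end{abstract}

\section{Introduction}

This paper is concerned with the compressible Euler equations
\begin{equation}\label{euler}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+P)_x=-g\rho\quad (x>0),\qquad \rho u|_{x=0}=0,
\end{equation}
where $P=A\rho^\gamma$, $\gamma>1$ and $g>0$. Put
\[
\nu=\frac1{\gamma-1},\qquad \mu=\nu+\frac12 .
\]
After scaling, $A=1/\gamma$, $g=\nu$, and the equilibrium is $\bar\rho=(1-x)_+^\nu$. We label a particle by its depth $z\in[0,1]$ at equilibrium and write its position as $x=1-z+y(t,z)$. Then $\rho=z^\nu/(1-y_z)$, $u=y_t$, and \eqref{euler} becomes
\begin{equation}\label{lag}
y_{tt}=\frac1{\gamma z^{\nu}}\frac{\partial}{\partial z}\Big(z^{\nu+1}\big((1-y_z)^{-\gamma}-1\big)\Big),\qquad y|_{z=1}=0 .
\end{equation}
A \emph{smooth solution} is one which is $C^\infty$ up to $z=0$ and $z=1$ and has $y_z<1$. For such a solution $\partial_x\rho^{\gamma-1}$ is finite and negative at the free boundary $z=0$. This is the physical vacuum condition, for which the local theory is due to \cite{JM,CS}.

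The linearization of \eqref{lag} is $y_{tt}=\triangle y$, where $\triangle=z\partial_z^2+(\nu+1)\partial_z$. Let $\Phi_\nu$ be the entire function with $J_\nu(x)=(x/2)^\nu\Phi_\nu(x^2/4)$, let $j_{\nu,n}$ be the $n$-th positive zero of $J_\nu$, and let $\lambda_n=j_{\nu,n}^2/4$. The $n$-th linear mode is
\[
y_1=\cos(\sqrt{\lambda_n}\,t)\,\Phi_\nu(\lambda_nz).
\]
Hsu, Lin, Makino and Yang \cite{HLMY} proved, for $1<\gamma\le2$ and given $T$ and $K$, that there is a smooth solution
\begin{equation}\label{old}
y=\sum_{k=1}^K\varepsilon^ky_k(t,z)+O(\varepsilon^{K+1})\qquad(0\le t\le T)
\end{equation}
when $|\varepsilon|\le\varepsilon_1(T,K)$. Their $y_k$ may contain powers of $t$, and they record the existence of periodic solutions as an open problem.

Later results of this kind, by Makino \cite{M1,M2} for spherical atmospheres and stars and by Jang \cite{J} for Lane--Emden stars, also concern finite time intervals. For $\gamma=2$ the system describes shallow water between a beach and a wall, and formal asymptotic periodic solutions are constructed in \cite{DKMN}. Temple and Young \cite{TY} obtain periodic solutions of a different problem, the non-isentropic equations without gravity or vacuum, for generic entropy profiles. We know of no earlier construction of an exact non-trivial periodic solution of \eqref{lag}.

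We replace \eqref{old} by
\begin{equation}\label{new}
y=\sum_{k=1}^K\varepsilon^kY_k(\omega t,z)+O(\varepsilon^{K+1})\qquad(-\infty<t<\infty).
\end{equation}
Here $y$ is a smooth solution with exact period $2\pi/\omega$, the frequency is $\omega=\sqrt{\lambda_n}+O(\varepsilon^2)$, and $Y_1(\sqrt{\lambda_n}t,z)=y_1$. Theorems \ref{main}--\ref{neg} of Section 4 give the following.
\begin{itemize}
\item For every $\gamma\neq3$ and every $K$, such solutions exist for all but finitely many $n$ and all small $\varepsilon$. In particular the problem of \cite{HLMY} has a positive answer in the whole range $1<\gamma\le2$.
\item They exist for every $n$ and $K$ if $\gamma=5/3,7/5,9/7,\dots$, or if $\gamma$ avoids a certain countable set.
\item Exceptions do occur. For $\gamma=3$ there is no small periodic solution other than $0$. For each $n$, \eqref{new} is impossible for infinitely many $\gamma\in(1,2)$.
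\end{itemize}

Let us indicate where the difficulty lies. The hodograph transformation of Carrier and Greenspan \cite{CG} makes the equations linear and fixes the vacuum boundary, but it turns the ground into an unknown curve. We derive an integral equation for this curve. Its linearization contains compositions with a circle map, the map from the time a sound wave leaves the ground to the time it returns. Such maps are familiar from linear waves with a moving wall \cite{LP}. We take as unknown the conjugacy of this map to a rotation, following the usual device of KAM theory \cite{Mo}. The principal part of the linearized operator then turns out to have constant coefficients. Small divisors remain, and we treat them by the separation of singular sites, an idea of Craig and Wayne \cite{CW}.

\section{Preparatory reduction to an integral equation}

We fix $n$ and write $j=j_{\nu,n}$. The mean of a $2\pi$-periodic function is denoted by $[f]$, and $\Pi f=f-[f]$. Constants may depend on $\gamma,n,K$.

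\subsection{The sound speed at the ground}

If $y$ solves the equation in \eqref{lag} on $0\le z\le z_*$ and vanishes at $z_*$, then $z_*^{-1}y(\sqrt{z_*}\,t,z_*z)$ solves \eqref{lag}. Hence solutions of frequency $\omega$ correspond to $2\pi$-periodic solutions on $[0,z_*]$ with $z_*=\omega^2$, and we work with the latter. In the variables
\[
m=\frac{z^{\nu+1}}{\nu+1},\qquad \zeta=z(1-y_z)^{-1/\nu},\qquad \tau=t+\frac{y_t}{\nu}
\]
the problem reads
\begin{equation}\label{psys}
\tau_t=\zeta^\nu\zeta_m,\qquad \zeta_t=\zeta^{\nu+1}\tau_m,\qquad \tau|_{z=z_*}=t .
\end{equation}
Let $R(t)=2\sqrt{\zeta(t,z_*)}$, which is twice the sound speed at the ground.

For any positive $2\pi$-periodic function $R$ define
\[
\Psi_R(s)=\int_{-\infty}^\infty\big(R(t)^2-(t-s)^2\big)_+^{\mu}\,dt .
\]
For $k\ge1$ the $k$-th Fourier coefficient of $\Psi_R$ is $[e^{-ikt}H_k(R)]$, where, by Poisson's integral,
\begin{gather*}
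H_k(\varrho)=\int_{-\varrho}^{\varrho}(\varrho^2-\xi^2)^\mu\cos k\xi\,d\xi=c_\nu k^{-\nu-1}\varrho^{\nu+1}J_{\nu+1}(k\varrho),\\
H_k'(\varrho)=c_\nu k^{-\nu}\varrho^{\nu+1}J_\nu(k\varrho),\qquad c_\nu>0.
\end{gather*}
Note that $\zeta^{\nu+1}\Phi_{\nu+1}(k^2\zeta)$ is a constant multiple of $H_k(2\sqrt\zeta)$, that its derivative is $\zeta^\nu\Phi_\nu(k^2\zeta)$, and that $\Phi_\nu'=-\Phi_{\nu+1}$.

\begin{proposition}\label{nec}
For every smooth $2\pi$-periodic solution, $\Psi_R$ is constant.
\end{proposition}
Proof. By \eqref{psys},
\[
\partial_t\big(e^{-ik\tau}\Phi_\nu(k^2\zeta)\big)=-ik\,\partial_m\big(e^{-ik\tau}\zeta^{\nu+1}\Phi_{\nu+1}(k^2\zeta)\big).
\]
(These are weak entropy pairs, cf.\ \cite{LPT}, in a falling frame.) Integration over the whole gas and over a period gives $[e^{-ikt}H_k(R)]=0$ for $k\geq1$. $\square$\medskip

For the converse, we say that a family of smooth functions \emph{has an expansion} if it equals $\sum_{k=0}^K\varepsilon^kf_k+O(\varepsilon^{K+1})$ in every $C^l$, with smooth $f_k$ independent of $\varepsilon$. By Taylor's formula this property survives smooth operations, composition, and inversion of maps close to the identity. By energy estimates, it passes from the coefficients and data of a linear strictly hyperbolic Cauchy problem to the solution.

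\begin{proposition}\label{suf}
Let $R=j+\varepsilon\cos t+O(\varepsilon^2)$ be a family of even $2\pi$-periodic functions which has an expansion, and let each $\Psi_R$ be constant. Then for small $\varepsilon$ there is a smooth solution $Y(\omega t,z)$ of \eqref{lag}, with $Y(\sigma,z)$ $2\pi$-periodic in $\sigma$. Both $\omega$ and $Y$ have expansions, and with a constant $c_*\ne0$
\[
\omega=\sqrt{\lambda_n}+O(\varepsilon^2),\qquad Y=c_*\varepsilon\cos\sigma\,\Phi_\nu(\lambda_nz)+O(\varepsilon^2).
\]
\end{proposition}
Proof. Put $Z=R^2/4$, and consider the linear problem
\begin{equation}\label{side}
U_{\tau\tau}=\zeta U_{\zeta\zeta}+(\nu+1)U_\zeta;\qquad U=0,\quad U_\zeta=\frac{Z'}{Z-Z'^2}\quad\mbox{on }\zeta=Z(\tau).
\end{equation}
After the substitution $\zeta=\varrho Z(\tau)$, this is a strictly hyperbolic Cauchy problem on the circle with $\varrho$ as evolution variable. So there is a solution on $1/4\le\varrho\le1$. It is odd and periodic in $\tau$ and has an expansion. Along $\zeta=Z(\tau)$ we have $U_\tau=-Z'U_\zeta$, and therefore
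\begin{equation}\label{wall}
\zeta^\nu U_\tau\,d\zeta+\zeta^{\nu+1}U_\zeta\,d\tau=\zeta^\nu d\zeta .
\end{equation}

For $k\neq0$ let $\psi=e^{-ik\tau}\Phi_\nu(k^2\zeta)$. It solves the same equation as $U$, so the form
\[
\zeta^\nu(\psi U_\tau-U\psi_\tau)\,d\zeta+\zeta^{\nu+1}(\psi U_\zeta-U\psi_\zeta)\,d\tau
\]
is closed. By \eqref{wall} its integral over a period of $\zeta=Z(\tau)$ is $\oint\psi\zeta^\nu d\zeta$. An integration by parts shows that this is a multiple of $[e^{-ik\tau}H_{|k|}(R)]=0$. Hence its integral over $\zeta=\zeta_0:=\lambda_n/2$ vanishes too. This says that the Fourier coefficient $\hat U_k(\zeta)$ has zero Wronskian with $\Phi_\nu(k^2\zeta)$. Thus $\hat U_k=A_k\Phi_\nu(k^2\zeta)$, while $\hat U_0=0$ by oddness.

The Bessel asymptotics give
\[
|A_k|\le C|k|^\mu\big(|\hat U_k|+|\hat U_k'|\big)(\zeta_0),\qquad |\partial_\zeta^l\Phi_\nu(k^2\zeta)|\le C_lk^{2l}\quad(\zeta\ge0).
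\]
So the Fourier series extends $U$ smoothly to $\zeta=0$, and the extension depends linearly and continuously in $C^\infty$ on the Cauchy data at $\zeta_0$. Therefore $U$ has an expansion on $0\le\varrho\le1$. From \eqref{side},
\[
U=c_1\varepsilon\sin\tau\,\Phi_\nu(\zeta)+O(\varepsilon^2),\qquad c_1=-\frac2{j\Phi_\nu'(\lambda_n)} .
\]

Now define
\[
t=\tau-U,\qquad m=\int_0^\zeta\xi^\nu\big(1-U_\tau(\tau,\xi)\big)d\xi,\qquad z=((\nu+1)m)^{\frac1{\nu+1}} .
\]
Then $m_\zeta=\zeta^\nu t_\tau$ and $m_\tau=\zeta^{\nu+1}t_\zeta$. The quotient $z/\zeta$ is smooth up to $\zeta=0$ and equals $1+c_1\varepsilon\cos\tau\,\Phi_\nu'(\zeta)+O(\varepsilon^2)$. By \eqref{wall}, $z$ is a constant $z_*$ on $\zeta=Z(\tau)$, and averaging in $\tau$ gives $z_*=\lambda_n+O(\varepsilon^2)$. Thus $(\tau,\zeta)\mapsto(t,z)$ is a diffeomorphism, close to the identity, of $\{0\le\zeta\le Z(\tau)\}$ onto $\mathbb R\times[0,z_*]$. Inverting its Jacobian matrix, we obtain \eqref{psys}.

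Put $y=\int_z^{z_*}\big((z'/\zeta(t,z'))^\nu-1\big)dz'$. The second equation of \eqref{psys} and the boundary condition give $y_t=\nu(\tau-t)$. The first equation is then the equation in \eqref{lag}. Finally $y=-\nu c_1\varepsilon\cos t\,\Phi_\nu(z)+O(\varepsilon^2)$, and it remains to rescale. $\square$

\subsection{Conjugation to a rotation}

Let $\alpha$ be close to $j$, and let $\varphi(\theta)=\theta+p(\theta)$ with $p$ small, odd and $2\pi$-periodic. Write $\varphi_\pm(\theta)=\varphi(\theta\pm\alpha)$. The curve
\begin{equation}\label{curve}
t=\tfrac12(\varphi_++\varphi_-),\qquad R=\tfrac12(\varphi_+-\varphi_-)
\end{equation}
is the graph of an even periodic function $R(t)$. The circle map $t-R(t)\mapsto t+R(t)$ is conjugated by $\varphi$ to the rotation by $2\alpha$. We put $F(p,\alpha)=\Psi_R\circ\varphi$, which is even, and we have to solve
\[
\Pi F(p,\alpha)=0 .
\]

Introduce
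\[
a_\pm(\sigma,\xi)=\int_0^1\varphi'\big(\sigma+\lambda\alpha(\xi\pm1)\big)d\lambda,\qquad a_0=\tfrac12\big((1+\xi)a_++(1-\xi)a_-\big).
\]
At $\theta=\sigma+\alpha\xi$ we have $R=\alpha a_0$ and
\[
R^2-(t-\varphi(\sigma))^2=(\varphi_+-\varphi(\sigma))(\varphi(\sigma)-\varphi_-)=\alpha^2(1-\xi^2)a_+a_- .
\]
Consequently
\begin{equation}\label{F}
F(\sigma)=\alpha^{2\mu+1}\int_{-1}^1(1-\xi^2)^\mu(a_+a_-)^\mu\,t'(\sigma+\alpha\xi)\,d\xi .
\end{equation}

We use the norms
\[
\|f\|_{s,r}=\sum_{k\in\mathbb Z}|\hat f_k|e^{s|k|}\langle k\rangle^r,\qquad \|f\|_s=\|f\|_{s,0},\qquad\langle k\rangle=1+|k|,\qquad \tfrac12\le s\le1 .
\]
For $r\ge0$ they are translation invariant algebra norms. Fix $d=\lceil\mu\rceil+10$. By \eqref{F}, $F$ is an analytic map from a fixed ball of $\|\cdot\|_{s,d}$ into $\|\cdot\|_s$, and it is $C^1$ in $\alpha$. The bounds are uniform in $s$.

To describe the derivative, put $W=(R/\alpha)^\mu\varphi_+'\varphi_-'$, a function of $\theta$, and
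\begin{align*}
A_0h(\sigma)&=\int_{-1}^1(1-\xi^2)^{\mu-1}b(\sigma,\xi)h(\sigma+\alpha\xi)\,d\xi,\qquad b=\Big(\frac{a_+a_-}{\varphi'(\sigma)a_0}\Big)^{\mu-1},\\
\mathcal Ah&=A_0h+[h/W]\big((\varphi')^{1-\mu}-A_0W\big).
\end{align*}
At $\xi=\pm1$ we have $a_\mp=\varphi'(\sigma)$ and $a_0=a_\pm$. Hence
\begin{equation}\label{ends}
b(\sigma,\pm1)=1 .
\end{equation}
This identity is the reason why $\mathcal A$ has a principal part with constant coefficients.

\begin{proposition}\label{der}
For even $h$ define $f_h$ by $f_h(t(\theta))=\varphi_+'\varphi_-'\,\Pi(h/W)/(2t')$. The derivative of $\Psi_R$ with respect to $R$ in the direction $f_h$ satisfies
\begin{equation}\label{d1}
D\Psi_R(f_h)\circ\varphi=\mu\alpha^{2\mu}(\varphi')^{\mu-1}\mathcal Ah+\mathrm{const}.
\end{equation}
If $w$ is odd and $w(\theta+\alpha)-w(\theta-\alpha)=\Pi(h/W)$, then
\begin{equation}\label{d2}
D_pF(\varphi'w)=w\,\partial_\sigma F+\mu\alpha^{2\mu}(\varphi')^{\mu-1}\mathcal Ah+\mathrm{const}.
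\end{equation}
\end{proposition}
Proof. We have
\[
D\Psi_R(f)(s)=2\mu\int_{|t-s|<R(t)}(R^2-(t-s)^2)^{\mu-1}Rf\,dt,
\]
since both sides have Fourier coefficients $[e^{-ikt}H_{|k|}'(R)f]$. Put $s=\varphi(\sigma)$, $f=f_h$ and $t=t(\sigma+\alpha\xi)$. The right side becomes $\mu\alpha^{2\mu}(\varphi')^{\mu-1}A_0(h-[h/W]W)$, which gives \eqref{d1}.

If $p$ varies by $\dot p=\varphi'w$, the variation of $R$ at fixed $t$ is
\[
\frac{\dot Rt'-R'\dot t}{t'}=\frac{\varphi_+'\varphi_-'}{2t'}\big(w(\theta+\alpha)-w(\theta-\alpha)\big)=f_h .
\]
The variation of the argument $\varphi$ in $\Psi_R\circ\varphi$ contributes $w\,\partial_\sigma F$. $\square$

\section{Formal solution and admissible modes}

Put
\[
\mathcal R=\{k\ge1: J_\nu(kj)=0\},\qquad q=\frac{2\nu+1}j,\qquad Q_k=\frac{J_{\nu+1}(kj)}{J_\nu(kj)}\quad(k\notin\mathcal R).
\]
Of course $1\in\mathcal R$. By Bessel's equation and the recurrence relations, we have at $\varrho=j$
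\begin{equation}\label{Hk}
H_k''=(q-kQ_k)H_k'\quad(k\notin\mathcal R),\qquad H_k'=0,\quad H_k'''=qH_k''\ne0\quad(k\in\mathcal R).
\end{equation}
Given $K\ge1$, let $M=12(K+2)$. We call the $n$-th mode \emph{$K$-admissible} if the following two conditions hold.
\begin{enumerate}
\item[(H1)] $\sin\ell j\ne0$ for $1\le\ell\le M$, and distinct elements of $\mathcal R$ differ by more than $M$.
\item[(H2)] $T_L\ne0$ for every $L\in\mathcal R$, where
\[
T_1=Q_2+2\cot j,\qquad T_L=Q_2+q-(L+1)Q_{L+1}-(L-1)Q_{L-1}\quad(L>1).
\]
\end{enumerate}
The set $\mathcal R$ is allowed to be infinite. This freedom is what enables us to treat every $\gamma\neq3$. The conditions are verified in the Appendix, and are assumed in this section.

\begin{proposition}\label{formal}
There are polynomials
\[
p_\varepsilon=\sum_{k=1}^M\varepsilon^kp^{(k)},\qquad \alpha_\varepsilon=j-\tfrac14T_1\varepsilon^2+\cdots
\]
such that $\|\Pi F(p_\varepsilon,\alpha_\varepsilon)\|_1=O(\varepsilon^{M+1})$. Here $p^{(k)}$ is a real odd trigonometric polynomial of degree at most $k$, and $p^{(1)}=\sin\theta/\sin j$. The corresponding curve is
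\begin{equation}\label{R2}
R=j+\varepsilon\cos t+\varepsilon^2(h_0+h_2\cos2t)+O(\varepsilon^3),\qquad h_0=-\frac{Q_2}4,\quad h_2=\frac{Q_2}2-\frac q4 .
\end{equation}
\end{proposition}
Proof. We have $\Pi F(0,\alpha)=0$ and
\[
D_pF(0,\alpha)\sin l\theta=\sin(l\alpha)H_l'(\alpha)\cos l\theta .
\]
Since \eqref{F} commutes with translations, its multilinear terms add the degrees of trigonometric polynomials. Let $\alpha_k$ be the coefficients of $\alpha_\varepsilon$. The equation at order $\varepsilon^k$, $2\le k\le M$, is then
\[
D_pF(0,j)p^{(k)}+\alpha_{k-1}H_1''(j)\cos\theta=\mbox{a known combination of }\cos\theta,\dots,\cos k\theta .
\]
By (H1) it determines $\alpha_{k-1}$ and a $p^{(k)}$ without $\sin\theta$ term. For $k=2$ only $\cos2\theta$ occurs on the right. So $\alpha_1=0$, and $R$ has the form \eqref{R2} with some $h_0,h_2$.

The equations $[\cos kt\,H_k(R)]=O(\varepsilon^{M+1})$ for $k=2$ and $k=1$ give
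\[
H_2'h_2+\tfrac14H_2''=0,\qquad H_1''(h_0+\tfrac12h_2)+\tfrac18H_1'''=0 .
\]
With \eqref{Hk} these yield the stated values. By \eqref{curve}, $t=\theta+\varepsilon\cot j\sin\theta+O(\varepsilon^2)$, so the mean of $R$ in $t$ is $\alpha+\frac12\varepsilon^2\cot j+O(\varepsilon^3)$. Thus $\alpha_2=h_0-\frac12\cot j=-T_1/4$. $\square$\medskip

The next lemma shows that the amplitude detunes each exact resonance.

\begin{lemma}\label{detune}
Let $L\in\mathcal R$, let $R$ satisfy \eqref{R2}, and let $f=\cos Lt+O(\varepsilon)$ be even, the errors being measured in the supremum norm. If $L=1$, assume also that $[f]=\varepsilon\cot j+O(\varepsilon^2)$. Then for small $\varepsilon$ one of the numbers
\[
\Theta_k=2[\cos kt\,H_k'(R)f],\qquad k\ge1,\quad |k-L|\le1,
\]
has modulus at least $c\varepsilon^2$, where $c>0$ is independent of $\varepsilon$.
\end{lemma}
Proof. Let $f_k$ be the cosine coefficients of $(f-\cos Lt)/\varepsilon$. For $k=L\pm1\ge1$,
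\[
\Theta_k=\varepsilon(H_k'f_k+\tfrac12H_k'')+O(\varepsilon^2).
\]
We may assume $|\Theta_k|\le\varepsilon^2$ for these $k$, and then $f_k=-\frac12(q-kQ_k)+O(\varepsilon)$. If $L>1$, so that $L>M$, we find
\[
\frac{\Theta_L}{\varepsilon^2H_L''}=\frac{f_{L+1}+f_{L-1}}2+h_0+\frac q4+O(\varepsilon)=-\frac{T_L}4+O(\varepsilon).
\]
If $L=1$, we find
\[
\frac{\Theta_1}{\varepsilon^2H_1''}=f_0+\frac{f_2}2+h_0+\frac{h_2}2+\frac{3q}8+O(\varepsilon)=\frac{T_1}2+O(\varepsilon).
\]
In both cases (H2) gives the assertion. $\square$

\section{Existence of time-periodic solutions}

We can now state the results.

\begin{theorem}\label{main}
Let $\gamma>1$, $K\ge1$, and let the $n$-th mode be $K$-admissible. There are $\varepsilon_0>0$ and smooth functions $Y_1,\dots,Y_K$ on $(\mathbb R/2\pi\mathbb Z)\times[0,1]$, with $Y_1=\cos\sigma\,\Phi_\nu(\lambda_nz)$, which have the following property. For every $|\varepsilon|\le\varepsilon_0$, problem \eqref{lag} has a smooth solution $y$ of period $2\pi/\omega$, where $\omega=\sqrt{\lambda_n}+O(\varepsilon^2)$, such that for every $l$
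\[
\Big\|y-\sum_{k=1}^K\varepsilon^kY_k(\omega t,z)\Big\|_{C^l(\mathbb R\times[0,1])}\le C_l|\varepsilon|^{K+1}.
\]
\end{theorem}

\begin{theorem}\label{adm}
\begin{enumerate}
\item[\rm(1)] If $\gamma\ne3$, then for each $K$ all but finitely many modes are $K$-admissible.
\item[\rm(2)] If $\gamma=(2l+3)/(2l+1)$ with $l=1,2,\dots$, then every mode is $K$-admissible for every $K$.
\item[\rm(3)] The conclusion of {\rm(2)} holds for all $\gamma>1$ outside a countable set.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{neg}
\begin{enumerate}
\item[\rm(1)] If $\gamma=3$, every smooth time-periodic solution of \eqref{lag} with sufficiently small $C^2$ norm is zero.
\item[\rm(2)] If $J_\nu(2j_{\nu,n})=0$, the conclusion of Theorem \ref{main} with $K=1$ fails along every sequence of non-zero $\varepsilon\to0$. For each $n$ this happens for infinitely many $\gamma\in(1,2)$.
\end{enumerate}
\end{theorem}

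\begin{remark}\rm
The frequency $\omega$ also has an expansion in $\varepsilon$. Inserting it into \eqref{new} on a bounded time interval gives back a formula of the type \eqref{old}, with its powers of $t$. The solutions are constructed for $\varepsilon$ in a Cantor-like set with gaps of length $O(\varepsilon^{K+1})$, and we do not claim that they depend continuously on $\varepsilon$. We have not decided which non-admissible modes, other than those of Theorem \ref{neg}, can be continued.
\end{remark}

\subsection{The iteration}

Let $\eta>0$ be small, let $I$ be $[\eta,2\eta]$ or $[-2\eta,-\eta]$, and put $\kappa=\eta^{K+2}$. For $\varepsilon\in I$ we consider
\begin{equation}\label{class}
\alpha=\alpha_\varepsilon,\qquad p=p_\varepsilon+v,\qquad v\mbox{ real and odd},\qquad\|v\|_{s,d}\le\kappa^3 .
\end{equation}
By (H2), $|d\alpha_\varepsilon/d\varepsilon|$ is comparable to $\eta$ on $I$. Hence the condition
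\begin{equation}\label{dio}
|\sin\ell\alpha_\varepsilon|\ge\kappa\ell^{-2}\qquad(\ell\ge1)
\end{equation}
fails on a subset of $I$ of measure at most
\[
C\sum_{\ell\geq1}(1+\ell\eta^2)\kappa\eta^{-1}\ell^{-3}\le C\kappa/\eta .
\]

The following lemma is proved in Section 5. Its constants do not depend on $\eta$ or $s$.

\begin{lemma}\label{lin}
There is $k_0$ such that for small $\eta$ one can define, under \eqref{class}, numbers $D_k(\varepsilon,v)$, $k\ge1$, continuous in $\varepsilon$ and independent of $s$, with these properties.
\begin{enumerate}
\item[\rm(i)] $|D_k(\varepsilon,v)-D_k(\varepsilon,v')|\le C\|v-v'\|_{1/2,d}$.
\item[\rm(ii)] $|D_k|\ge2\kappa$ for $k<k_0$. If $k\ge k_0$ and $v=v(\varepsilon)$ is constant on each of $N$ intervals partitioning $I$, then
\[
\mathrm{meas}\{\varepsilon\in I:|D_k(\varepsilon,v(\varepsilon))|<2\kappa/k\}\le C(N+k\eta^2)\kappa\eta^{-1}k^{-3}.
\]
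\item[\rm(iii)] If \eqref{dio} holds and $|D_k|\ge\kappa/k$ for all $k\geq1$, then for each real even $f$ with $\|f\|_s<\infty$ the equation $\mathcal Ah=f$ has a real even solution with
\[
\|h\|_{s,-\mu-2}\le C\kappa^{-1}\|f\|_s .
\]
\end{enumerate}
\end{lemma}

\noindent{\bf Proof of Theorem \ref{main}.} We first describe one Newton step. Suppose that the hypotheses of (iii) hold and $\|\Pi F(p,\alpha)\|_s\le E$. Solve
\[
\mathcal Ah=-(\mu\alpha^{2\mu})^{-1}(\varphi')^{1-\mu}\,\Pi F .
\]
Then solve the difference equation of Proposition \ref{der} for $w$. This amounts to dividing the $\ell$-th cosine coefficient by $2\sin\ell\alpha$. Put $u=\varphi'w$. By \eqref{dio} and Cauchy estimates there is $a=a(\nu)\geq1$ such that, for $1/2\le s'<s$,
\begin{equation}\label{step1}
\|w\|_{s',d}+\|u\|_{s',d}\le C(s-s')^{-a}\kappa^{-2}E .
\end{equation}
By \eqref{d2}, $\Pi(F+D_pF(u))=\Pi(w\,\partial_\sigma F)$. Taylor's formula then gives, as long as $\|u\|_{s',d}$ is small,
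\begin{equation}\label{step2}
\|\Pi F(p+u,\alpha)\|_{s'}\le C(s-s')^{-2a}\kappa^{-4}E^2 .
\end{equation}

To control the dependence on $\varepsilon$, we make the corrections piecewise constant in $\varepsilon$. Put
\[
s_r=\tfrac12+2^{-r-1},\qquad E_0=\kappa^{12}=\eta^M,\qquad E_{r+1}=E_r^{3/2}.
\]
Let $C_1$ be a bound for $\|\partial_\varepsilon\Pi F(p_\varepsilon+v,\alpha_\varepsilon)\|_s$ with $v$ fixed as in \eqref{class}. Let $\mathcal P_0=\{I\}$. For $r\ge1$ let $\mathcal P_r$ be a dyadic partition of $I$ into intervals of length between $E_r/(4C_1)$ and $E_r/(2C_1)$. These partitions are nested.

We construct functions $v_r(\varepsilon)$, constant on the intervals of $\mathcal P_r$, and decreasing sets $\mathcal G_r\subset I$ on which \eqref{dio} holds together with
\begin{equation}\label{ind}
\|\Pi F(p_\varepsilon+v_r,\alpha_\varepsilon)\|_{s_r}\le E_r,\qquad |D_k(\varepsilon,v_r)|\ge(1+2^{-r})\kappa/k\quad(k\ge1).
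\end{equation}
Take $v_0=0$. By Proposition \ref{formal} and (ii), we can choose $\mathcal G_0$ with $\mathrm{meas}(I\setminus\mathcal G_0)\le C\kappa/\eta$.

Suppose $v_r$ and $\mathcal G_r$ are given. In each interval of $\mathcal P_{r+1}$ which meets $\mathcal G_r$, choose one point of $\mathcal G_r$ and perform the Newton step there, with $s=s_r$ and $s'=s_{r+1}$. Put $v_{r+1}=v_r+u$ on that whole interval. On the other intervals put $v_{r+1}=v_r$. By \eqref{step1},
\begin{equation}\label{incr}
\|v_{r+1}-v_r\|_{s_{r+1},d}\le C^{r+1}\kappa^{-2}E_r .
\end{equation}
These bounds have sum at most $C\kappa^{10}$, so \eqref{class} is preserved. By \eqref{step2} the new error at a chosen point is at most $C^{r+1}\kappa^{-4}E_r^2\le E_{r+1}/2$. By the choice of $\mathcal P_{r+1}$, it is at most $E_{r+1}$ throughout the interval.

By (i) and \eqref{incr}, the second inequality in \eqref{ind} passes from $r$ to $r+1$ on $\mathcal G_r$ for all
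\[
k\le k^*_r:=C^{-r-1}\kappa^3/E_r ,
\]
with a suitable $C$. Note that $k_r^*\geq k_0$. Define $\mathcal G_{r+1}$ by removing from $\mathcal G_r$ the points where it fails for some $k>k_r^*$. By (ii), with $N\le C\eta E_r^{-3/2}$,
\[
\mathrm{meas}(\mathcal G_r\setminus\mathcal G_{r+1})\le C\kappa\Big(\frac{E_r^{-3/2}}{(k_r^*)^2}+\frac{\eta}{k_r^*}\Big)\le C^{r+1}\big(\kappa^{-5}E_r^{1/2}+\kappa^{-2}E_r\big).
\]
The sum over $r$ is at most $C\kappa$. So $\mathcal G=\bigcap\mathcal G_r$ satisfies $\mathrm{meas}(I\setminus\mathcal G)\le C\eta^{K+1}$.

For $\varepsilon'\in\mathcal G$ the $v_r$ converge to some $v$ with $\|v\|_{1/2,d}\le\kappa^3$ and $\Pi F(p_{\varepsilon'}+v,\alpha_{\varepsilon'})=0$. Any $\varepsilon\in I$ lies within $C\eta^{K+1}$ of some $\varepsilon'\in\mathcal G$, and we assign to $\varepsilon$ the curve $R$ obtained at $\varepsilon'$. It has constant $\Psi_R$. In every $C^l$ it differs by $O(\varepsilon^{K+1})$ from the curve defined by $(p_\varepsilon,\alpha_\varepsilon)$. As $\eta$ runs through the small dyadic numbers, we obtain a family to which Proposition \ref{suf} applies. Replacing $\varepsilon$ by $\varepsilon/c_*$ completes the proof. $\square$

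\subsection{The exceptional cases}

\noindent{\bf Proof of Theorem \ref{neg}.} (1) Here $\mu=1$. The derivative $R'$ is unchanged by the scaling of Section 2, so $|R'|<1$ when $y$ is small in $C^2$. Define $t_\pm(s)$ by $t_-+R(t_-)=s=t_+-R(t_+)$. By Proposition \ref{nec},
\[
0=\Psi_R'(s)=2\int_{t_-}^{t_+}(t-s)\,dt=R(t_+)^2-R(t_-)^2 .
\]
So the increasing map $t_-\mapsto t_+$ preserves $R$, and its $l$-th iterate is $t\mapsto t+2lR(t)$. Hence $1+2lR'\ge0$ for every $l$, and the periodic function $R$ is constant. Thus $y_z(t,1)$ is constant.

Multiply \eqref{lag} by $z^\nu$ and integrate over $[0,1]$ and over a period. This shows that the constant is $0$. So $y$ has zero Cauchy data on $z=1$. For $z>0$ the equation is strictly hyperbolic with $z$ as evolution variable, and uniqueness gives $y=0$.

(2) Such solutions would give
\[
R=2\omega+c\varepsilon\cos t+O(\varepsilon^2),\qquad 2\omega\to j,
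\]
with $c$ bounded and bounded away from $0$. By Proposition \ref{nec},
\[
0=[\cos2t\,H_2(R)]=H_2'(2\omega)\,O(\varepsilon^2)+\tfrac18H_2''(2\omega)c^2\varepsilon^2+O(\varepsilon^3).
\]
This is impossible, since $H_2'(j)=0\ne H_2''(j)$.

Now fix $n$ and $\nu_0\ge1$, and take $l$ so large that $j_{\nu_0,l}>2j_{\nu_0,n}$. The ratio $j_{\nu,l}/j_{\nu,n}$ is continuous in $\nu$. It tends to $1$ as $\nu\to\infty$, because $j_{\nu,l}\sim\nu$ for fixed $l$ \cite[\S10.21]{DLMF}. So it equals $2$ for some $\nu>\nu_0$. $\square$\medskip

The last argument also disproves the conjecture in \cite[\S3.1]{HLMY} that $J_\nu(Lj_{\nu,n})\ne0$ for all $\nu\ge1$ and all integers $L\ge2$.

\section{Estimate of the inverse of the linearized operator}

This section proves Lemma \ref{lin}.

\subsection{The matrix of $\mathcal A$}

We represent operators on even functions in the basis $e_l=\cos l\theta$, $l\ge0$. Put $\Lambda e_l=\langle l\rangle e_l$ and
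\[
|B|=\sup_l\sum_k|B_{kl}|\,e^{s|k-l|}\langle k-l\rangle^2 .
\]
This is an algebra norm. It dominates the operator norms for $\|\cdot\|_s$ and for $\|\cdot\|_{s,-1}$. Write
\[
\mathcal A\Lambda^{\mu+1}=X+B,
\]
where $X=X(\alpha)$ is the value at $p=0$. Then $X$ is diagonal, with $x_0=1$ and
\[
x_k=\langle k\rangle^{\mu+1}\int_{-1}^1(1-\xi^2)^{\mu-1}\cos k\alpha\xi\,d\xi=\mathrm{const}\cdot\langle k\rangle^{\mu+1}(k\alpha)^{-\nu}J_\nu(k\alpha)\qquad(k\geq1).
\]
With $\beta=\mu\pi/2$ and a smooth $c(\alpha)>0$, we have
\begin{equation}\label{xk}
\begin{split}
x_k&=c(\alpha)k\big(\cos(k\alpha-\beta)+O(1/k)\big),\\
\partial_\alpha x_k&=-c(\alpha)k^2\big(\sin(k\alpha-\beta)+O(1/k)\big).
\end{split}
\end{equation}

\begin{proposition}\label{B}
The matrices $B$ and $(\partial_\alpha B)\Lambda^{-1}$ are analytic functions of $p$ in a fixed ball of $\|\cdot\|_{s,d}$, and their norms $|\cdot|$ are at most $C\|p\|_{s,d}$. For fixed $\alpha$, the coefficient of $\varepsilon^r$ in $B(p_\varepsilon,\alpha)$ is supported in $|k-l|\le r$. The coefficient of $\varepsilon$ has zero diagonal.
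\end{proposition}
Proof. Let $N_0=\lceil\mu\rceil+2$. For a Banach space valued $\phi\in C^{N_0}[-1,1]$ and real $\lambda$,
\begin{equation}\label{osc}
\Big\|\int_{-1}^1(1-\xi^2)^\mu\phi(\xi)e^{i\lambda\xi}d\xi\Big\|\le C\langle\lambda\rangle^{-\mu-1}\|\phi\|_{C^{N_0}} .
\end{equation}
To see this, cut off smoothly at distance $1/|\lambda|$ from the end points, estimate the end pieces directly, and integrate the rest by parts $N_0$ times.

By \eqref{ends}, $b=1+(1-\xi^2)\tilde b$. By the choice of $d$, both $\tilde b$ and $\partial_\alpha\tilde b$ are $C^{N_0}$ in $\xi$ with values in $\|\cdot\|_{s,2}$. As such they are analytic in $p$ and vanish at $p=0$. The operator $A_0-A_0|_{p=0}$ sends $e^{il\sigma}$ to
\[
e^{il\sigma}\int_{-1}^1(1-\xi^2)^\mu\,\tilde b(\sigma,\xi)e^{il\alpha\xi}d\xi .
\]
By \eqref{osc} the integral has $\|\cdot\|_{s,2}$ norm at most $C\langle l\rangle^{-\mu-1}\|p\|_{s,d}$. A derivative in $\alpha$ costs at most a factor $C\langle l\rangle$. Passing from exponentials to cosines does not increase the distance between two frequencies.

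Since $|k-l|\le k+l$, the rank one part of $\mathcal A\Lambda^{\mu+1}$ has norm at most
\[
C\|(\varphi')^{1-\mu}-A_0W\|_{s,2}\,\|1/W\|_{s,\mu+3}.
\]
It is analytic in $p$, as is its derivative in $\alpha$, and its value at $p=0$ is included in $X$. This proves the bounds.

For $p=p_\varepsilon$, the coefficients of $\varepsilon^r$ in $\tilde b$, $1/W$ and $(\varphi')^{1-\mu}-A_0W$ are trigonometric polynomials of degree at most $r$. For $r=1$ they contain only the frequencies $\pm1$. This proves the statements on supports. $\square$

\subsection{Singular sites}

If $k\neq l$ are positive and $|x_k|,|x_l|\le1$, then \eqref{xk} gives
\begin{equation}\label{sep}
|\sin(k-l)\alpha|\le C/\min(k,l).
\end{equation}
By (H1) there is $k_1$ such that, for small $\eta$, this cannot happen with $|k-l|\le M$ and $\min(k,l)\ge k_1$. Fix $\delta\in(0,1)$ smaller than half of each non-zero $|x_k(j)|$ with $k\le k_1+M$, and put
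\[
S=\{k:|x_k(\alpha_\varepsilon)|<\delta\}.
\]
For small $\eta$, the elements of $S$ not exceeding $k_1+M$ belong to $\mathcal R$. Using (H1) again, we see that \emph{distinct elements of $S$ differ by more than $M$}.

Take a smooth function $\chi$ with $0\le\chi\le\delta$, equal to $\delta$ on $[-\delta/2,\delta/2]$ and to $0$ outside $(-\delta,\delta)$. Put $\tilde x_k=x_k+i\chi(x_k)$, so that $|\tilde x_k|\ge\delta/2$, and let $\tilde X=\mathrm{diag}(\tilde x_k)$. Under \eqref{class} the Neumann series defines
\[
G=(\tilde X+B)^{-1}=\tilde X^{-1}(1+B\tilde X^{-1})^{-1},\qquad |G-\tilde X^{-1}|\le C\eta .
\]
Let $G^{\rm far}$ be the part of $G$ with $|k-l|>M$. We claim that
\begin{equation}\label{far}
|G^{\rm far}|\le C\kappa^3 .
\end{equation}
Indeed, replacing $v$ by $0$ changes $G$ by $O(\kappa^3)$. Then freeze $\alpha$ and expand $G$ in the variable $\varepsilon$ of $p_\varepsilon$. By Proposition \ref{B} the coefficient of $\varepsilon^r$ is supported in $|k-l|\le r$, so the far part is $O(\eta^{M+1})$.

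We define
\[
V=(X+B)G=1-i\chi(X)G,\qquad D_k=V_{kk}=1-i\chi(x_k)G_{kk}.
\]
Thus
\begin{equation}\label{Dk}
D_k=x_k/\tilde x_k+O(\eta),
\end{equation}
and $D_k=1$ for $k\notin S$. All off-diagonal entries of $V$ lie in rows belonging to $S$.

\subsection{Proof of Lemma \ref{lin}}

Part (i) follows from Proposition \ref{B} and the resolvent identity.\medskip

\noindent\emph{Proof of {\rm(iii)}.} Let $D=\mathrm{diag}(D_k)$, and consider the sum $\sum_{k\ne l}|V_{kl}|e^{s|k-l|}$.

If $l\notin S$, the sum is at most $C\eta=C\eta|D_l|$. If $l\in S$, only sites $k\in S$ contribute, and these have $|k-l|>M$. By \eqref{sep} and \eqref{dio} they also satisfy $l\le C\kappa^{-1}|k-l|^2$. So by \eqref{far} and the weight $\langle k-l\rangle^2$ in the norm, the sum is at most $C\kappa^2/l\le C\kappa|D_l|$.

Therefore $\mathcal N=(V-D)D^{-1}$ has operator norm $O(\eta)$ for $\|\cdot\|_s$, and $V=(1+\mathcal N)D$. The function
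\[
h=\Lambda^{\mu+1}GD^{-1}(1+\mathcal N)^{-1}f
\]
solves $\mathcal Ah=f$. Since $|D_k^{-1}|\le\langle k\rangle/\kappa$ and $G$ is bounded for $\|\cdot\|_{s,-1}$, it satisfies the required estimate. As $\mathcal A$ is real, we may replace $h$ by its real part.\medskip

\noindent\emph{Proof of {\rm(ii)} for large $k$.} We differentiate in $\varepsilon$ with $v$ fixed. We have $|\partial_\varepsilon\tilde x_l|\le C\eta\langle l\rangle^2$. By Proposition \ref{B},
\[
\partial_\varepsilon B=B_1+B_2+B_3\Lambda,\qquad |B_1|\le C,\quad|B_2|\le C\eta,\quad|B_3|\le C\eta^2,
\]
where $B_1$ has zero diagonal. Insert these in $\partial_\varepsilon G=-G(\partial_\varepsilon\tilde X+\partial_\varepsilon B)G$. The off-diagonal part of $G$ has norm $O(\eta)$, and $\langle l\rangle\le\langle k\rangle\langle k-l\rangle$. Hence
\[
\partial_\varepsilon G_{kk}=-G_{kk}^2\,\partial_\varepsilon\tilde x_k+O(\eta+\eta^2k+\eta^3k^2).
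\]

Let $I_k=\{\varepsilon\in I:|x_k|\le\delta/10\}$. By \eqref{Dk}, the inequality $|D_k|<2\kappa/k$ can hold only in $I_k$. By \eqref{xk}, for large $k$ the set $I_k$ consists of at most $C(1+k\eta^2)$ intervals, and $|\partial_\varepsilon x_k|\ge c\eta k^2$ on them. There $\chi(x_k)=\delta$ and $\mathrm{Re}\,G_{kk}^2\le-1/(2\delta^2)$, and
\[
\partial_\varepsilon\,\mathrm{Im}\,D_k=\delta\,(\mathrm{Re}\,G_{kk}^2)\,\partial_\varepsilon x_k+O(\eta+\eta^2k+\eta^3k^2).
\]
So we can fix $k_0$ such that $|\partial_\varepsilon\,\mathrm{Im}\,D_k|\ge c\eta k^2$ on $I_k$ for all $k\ge k_0$ and small $\eta$.

The given partition cuts $I_k$ into at most $C(N+k\eta^2)$ intervals. On each of them $v$ is constant and $\mathrm{Im}\,D_k$ is monotone. Each therefore contributes a measure of at most $C(\kappa/k)/(\eta k^2)$, as required.\medskip

\noindent\emph{Proof of {\rm(ii)} for $k<k_0$.} If $k\notin\mathcal R$, then $x_k(j)\ne0$, and \eqref{Dk} gives $|D_k|\ge c$ for small $\eta$.

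Let $k=L\in\mathcal R$. Then $x_L=O(\eta^2)$ and $L\in S$. Put $h=\Lambda^{\mu+1}Ge_L$. By the separation of $S$ and \eqref{far}, in the supremum norm,
\[
h=\frac{\langle L\rangle^{\mu+1}}{i\delta}\,e_L+O(\eta),\qquad \mathcal Ah=Ve_L=D_Le_L+O(\kappa^3).
\]
Thus a fixed non-zero multiple $f$ of $f_h$ has the form $\cos Lt+O(\varepsilon)$. By \eqref{d1}, $D\Psi_R(f)$ is a constant up to an error $O(|D_L|+\kappa^3)$. So the numbers $\Theta_k$ of Lemma \ref{detune} are $O(|D_L|+\kappa^3)$.

By the definition of $f_h$,
\[
\int_0^{2\pi}\frac{f}{\varphi_+'\varphi_-'}\,dt=0,\qquad\mbox{where}\quad \varphi_+'\varphi_-'=1+2\varepsilon\cot j\cos t+O(\varepsilon^2).
\]
For $L=1$ this gives $[f]=\varepsilon\cot j+O(\varepsilon^2)$. The curve $R$ satisfies \eqref{R2} because $v=O(\kappa^3)$. So Lemma \ref{detune} applies, and it yields $|D_L|\ge c\eta^2\ge2\kappa$. Only finitely many $L$ are involved, so $c$ may be taken independent of $L$. $\square$

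\section*{Appendix. Proof of Theorem \ref{adm}}

Assume $\nu\ne1/2$, so that $c_0=(4\nu^2-1)/8\ne0$. We use the modulus and phase representation \cite[\S10.18]{DLMF}: $J_\nu=\mathsf M\cos\vartheta$ with $\mathsf M>0$ and, as $x\to\infty$,
\[
\vartheta=x-\beta+\frac{c_0}x+O(x^{-3}),\qquad\vartheta'=1+O(x^{-2}),\qquad\frac{\mathsf M'}{\mathsf M}=-\frac1{2x}+O(x^{-3}).
\]
Since $J_{\nu+1}=(\nu/x)J_\nu-J_\nu'$, this gives
\begin{equation}\label{Q}
\frac{J_{\nu+1}(x)}{J_\nu(x)}=\frac{2\nu+1}{2x}+O(x^{-3})+\big(1+O(x^{-2})\big)\tan\vartheta(x).
\end{equation}
All congruences below are modulo $\pi$. Put $j_\infty=\beta+\pi/2$. From $\vartheta(j)\equiv\pi/2$ we get
\[
j\equiv j_\infty-\frac{c_0}j+O(j^{-3})\qquad(n\to\infty).
\]

\noindent{\bf Condition (H1) for large $n$.} Fix $\ell\ge1$. Uniformly in $k\ge1$,
\begin{gather*}
\ell j\equiv\ell j_\infty-\frac{c_0\ell}j+O(j^{-3}),\\
\vartheta((k+\ell)j)-\vartheta(kj)\equiv\ell j_\infty-\frac{c_0\ell}j\Big(1+\frac1{k(k+\ell)}\Big)+O(j^{-3}).
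\end{gather*}
Whether or not $\ell j_\infty\equiv0$, neither quantity is congruent to $0$ when $n$ is large. So for every $M$, (H1) holds for all large $n$.\medskip

\noindent{\bf The case $\nu\notin\frac12+\mathbb Z$.} Here $j_\infty\notin\frac\pi2\mathbb Z$, so $\cot j$ has a finite non-zero limit. For $L\in\mathcal R$ and $L\pm1\ge1$ we have, uniformly in $L$,
\[
\vartheta((L\pm1)j)\equiv\frac\pi2\pm j+O\Big(\frac1{Lj}\Big),\qquad\mbox{hence}\qquad Q_{L\pm1}=\mp\cot j+O\Big(\frac1{Lj}\Big).
\]
In particular $Q_2=-\cot j+O(1/j)$. It follows that $T_L=\cot j+O(1/j)$, uniformly in $L\in\mathcal R$, the case $L=1$ included. So (H2) holds for large $n$. This proves (1) for these $\nu$.\medskip

\noindent{\bf The case $\nu=\frac32,\frac52,\dots$.} These are the exponents in (2). First we show that $T_1\ne0$ for large $n$. We have
\[
\vartheta(2j)\equiv\frac\pi2+j_\infty-\frac{3c_0}{2j}+O(j^{-3}).
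\]
If $j_\infty\equiv0$, then $\cot j\sim-j/c_0$, and \eqref{Q} gives $Q_2\sim2j/(3c_0)$. So $T_1\sim-4j/(3c_0)$. Otherwise $j_\infty\equiv\pi/2$. Then $\cot j\sim c_0/j$ and $jQ_2\to(2\nu+1-6c_0)/4$. So $jT_1\to(2\nu+1+2c_0)/4>0$.

Next, for half-integer order,
\[
J_\nu(x)=(2\pi x)^{-1/2}\big(e^{ix}P_\nu(1/x)+e^{-ix}\overline{P_\nu}(1/x)\big),
\]
where $P_\nu$ is a polynomial over $\mathbb Q(i)$ without positive zeros \cite[\S\S10.18, 10.49]{DLMF}. Hence
\[
e^{2ij}=-\overline{P_\nu}(1/j)/P_\nu(1/j).
\]
The Hermite--Lindemann theorem states that $e^a$ is transcendental for algebraic $a\neq0$. It follows that $j$ is transcendental.

By the same formula for $e^{2ij}$, each of the equations
\begin{equation}\label{three}
\begin{gathered}
\sin\ell j=0\quad(\ell\ge1),\qquad J_\nu(kj)=0\quad(k\ge2),\\
J_{\nu+1}(2j)\sin j+2J_\nu(2j)\cos j=0
\end{gathered}
\end{equation}
is equivalent to the vanishing at $j$ of a rational function over $\mathbb Q(i)$ which does not depend on $n$. If one of them held for some $n$, that rational function would vanish identically, and the equation would hold for all $n$. But we have shown that each of them fails for large $n$. So none of them ever holds. This means that $\mathcal R=\{1\}$, that $\sin\ell j\ne0$ for all $\ell\geq1$, and that $T_1\ne0$. This proves (2) and completes the proof of (1).\medskip

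\noindent{\bf Proof of (3).} For fixed $n$, the simple zero $j_{\nu,n}$ is a real analytic function of $\nu\in(0,\infty)$. So are the left sides in \eqref{three}, and they do not vanish at $\nu=3/2$. Each therefore has only countably many zeros. Outside the union of these sets over all $n,k,\ell$, every mode is $K$-admissible for every $K$. $\square$

\end{document}
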